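# Rectifiability of class ∞ for minimizers and critical points of anisotropic integrands

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the support of an $m$ dimensional rectifiable current minimizing a smooth elliptic parametric integrand is covered, up to an $\mathscr H^m$ null set, by countably many submanifolds of class $\infty$. The codimension and the multiplicity are arbitrary. The same holds for stationary rectifiable varifolds whose real valued density is bounded away from zero, for a class of integrands that contains the area and, in codimension one, all smooth uniformly convex norms. The density bound cannot be omitted.

**MSC-classes 2020.** 49Q20 (Primary); 49Q15, 28A75 (Secondary).

## 1 Introduction

**Motivation.** Consider a rectifiable current that minimizes the integral of a smooth elliptic parametric integrand. By Almgren's theory, see [Alm68] and [Fed69, §5.3], its interior regular set is dense in the interior support and contains almost all points of multiplicity one. In codimension one the current splits locally into minimizers of multiplicity one, and regularity almost everywhere follows, see [Fed69, 5.3.19].

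In higher codimension there is no such splitting, and the monotonicity formulas used for the area are unavailable. On the singular set of higher multiplicity, the classical theory gives only the rectifiability of class $1$ contained in the definition of the current. This leaves the problem of determining the order of rectifiability of a minimizer. The same problem arises for stationary varifolds as soon as the integrand is anisotropic or the density is not an integer.

**Results of the present paper.** For the area and integer densities, Menne proved rectifiability of class $2$ in [Men13], assuming only locally bounded first variation. In the stationary case the following is proved in [BDF25].

**1.1 Theorem (Brena, De Lellis, Franceschini).** *The support of an $m$ dimensional integral varifold stationary for the area is countably $(\mathscr H^m,m)$ rectifiable of class $\infty$.*

Our main result solves the problem for minimizers of every smooth elliptic integrand. Throughout, $2\le m<n$ are integers and $U\subseteq\mathbf R^n$ is open.

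**1.2 Theorem.** *Suppose $F$ is an elliptic integrand of class $\infty$ on $U$, and $T$ is an $m$ dimensional locally rectifiable current with integer multiplicity and no boundary in $U$ which is $F$ minimizing.*

*Then the following two statements hold.*

1. *The set $\operatorname{spt}T$ is countably $(\mathscr H^m,m)$ rectifiable of class $\infty$.*
2. *For $\mathscr H^m$ a.e. $a\in\operatorname{spt}T$ and every positive integer $l$ there is an $m$ dimensional submanifold $M$ of class $\infty$ with $a\in M$ and*
$$\lim_{r\to0}r^{-l}\sup\{\operatorname{dist}(z,M):z\in\mathbf B(a,r)\cap\operatorname{spt}T\}=0.$$

The proof also applies to critical points. The condition on $F$ in the next theorem is defined below. It holds for the area, for all even integrands $C^2$ close to the area, and for all smooth uniformly convex norms in codimension one.

**1.3 Theorem.** *Suppose $F$ is an even, quadratically exposed integrand of class $\infty$ which does not depend on the point. Suppose $T$ is an $F$ stationary $m$ dimensional rectifiable varifold in $U$ whose real valued density is bounded below by a positive constant $\|T\|$ almost everywhere.*

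*Then both conclusions of 1.2 hold.*

Without the density bound, rectifiability of class $3$ fails even for the area, see 5.7. Neither theorem makes an assertion about the measure of the singular set.

We compare these theorems with the closest results known to us.

- For the area and integer densities, 1.1 has been improved to regularity almost everywhere in [Ope26]. That theorem covers neither other integrands nor real densities.
- For the area and real densities bounded below, Santilli [San21] obtained class $2$, assuming only bounded mean curvature. Thus 1.3 is new for the area too. Stationary varifolds with nonintegral density arise as limits of Ginzburg–Landau vortices, see [PS23].
- For anisotropic integrands in codimension one, Kolasiński and Santilli [KS25] obtained class $2$ for supports of locally finite measure, assuming bounded anisotropic mean curvature.
- For quadratically exposed integrands in any codimension, De Rosa, Firester and Tsiamis [DFT26] proved regularity of integral varifolds near flat points of density one.

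The starting point is Santilli's theory of approximate differentiability of higher order for sets [San19]. There, rectifiability of class $k$ is obtained from polynomial approximation at individual points. One works on a single graph of class $1$ and discards a remainder of density zero, for which no rate of decay is needed.

We bring this reduction into a blow up argument. At almost every point the surface is a single graph over a set of density one. Hence the first and second moments of its height, taken along vertical fibres, have zero variance in the limit. The blow up is therefore one solution of a linear elliptic system, whatever the multiplicity, and its Taylor polynomials improve the approximation. No multiple valued functions or Lipschitz approximations are needed.

The idea of reaching every order through excess decay relative to curved graphs, at points where the sheets mostly coincide, is due to [BDF25], with a precursor in [Sav18]. The other borrowed ideas are credited in 2.5 and 3.5.

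**Notation and basic definitions.** We follow [Fed69]. In particular $\mathbf U(a,r)$ and $\mathbf B(a,r)$ are open and closed balls, $\sim$ is set difference, $\bullet$ is the inner product, and $\boldsymbol\alpha(m)$ is the volume of the unit ball in $\mathbf R^m$. A set is *countably $(\mathscr H^m,m)$ rectifiable of class $k$*, where $1\le k\le\infty$, if countably many $m$ dimensional submanifolds of class $k$ cover $\mathscr H^m$ almost all of it.

*Coordinates.* We write $z=(x,y)\in\mathbf R^m\times\mathbf R^{n-m}$, $\pi(z)=x$, $\mathbf C(r)=\{z:|x|<r\}$ and $e=e_1\wedge\dots\wedge e_m$. For $p\in\operatorname{Hom}(\mathbf R^m,\mathbf R^{n-m})$ let
$$\gamma(p)=(e_1+pe_1)\wedge\dots\wedge(e_m+pe_m).$$
For an $m$ vector $\xi$ let $\xi^0=\xi\bullet e$, and define $\xi^1\in\operatorname{Hom}(\mathbf R^m,\mathbf R^{n-m})$ by
$$v\bullet\xi^1e_j=\xi\bullet(e_1\wedge\dots\wedge e_{j-1}\wedge v\wedge e_{j+1}\wedge\dots\wedge e_m).$$
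If $\xi$ is simple and $\xi^0>0$, then $\xi=\xi^0\gamma(\xi^1/\xi^0)$. For unit $\xi$ we put $\tau=|\xi-e|$, so that $|\xi^1|\le\tau$.

*Surfaces.* A *surface* $T=(W,\theta,\xi)$ in $U$ consists of:

- a countably $(\mathscr H^m,m)$ rectifiable Borel set $W\subseteq U$ of locally finite $\mathscr H^m$ measure;
- a locally summable Borel function $\theta:W\to(0,\infty)$;
- a Borel field $\xi$ of unit simple $m$ vectors orienting the approximate tangent planes of $W$.

We put $\|T\|=\theta\,\mathscr H^m\llcorner W$ and $\operatorname{spt}T=\operatorname{spt}\|T\|$, and we assume $W\subseteq\operatorname{spt}T$. Surfaces are restricted and pushed forward as currents. The varifolds in 1.3 become surfaces after any Borel choice of orientation. In integrals with respect to $\|T\|$, the symbol $\xi$ denotes the orientation of $T$.

*Integrands.* An *integrand* is a positive function $F(z,\xi)$ of class $\infty$, defined for $z\in U$ and nonzero simple $m$ vectors $\xi$, which is positively homogeneous of degree one in $\xi$. We set $F(z,0)=0$ and $F(T)=\int F(z,\xi)\,d\|T\|$. It is *even* if $F(z,-\xi)=F(z,\xi)$.

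It is *elliptic* [Fed69, 5.1.2] if for every $a\in U$ there is $c>0$ such that $F_0=F(a,\cdot)$ satisfies
$$F_0(S)-F_0(D)\ge c\,(\mathbf M(S)-\mathbf M(D))$$
whenever $S$ and $D$ are compactly supported integer rectifiable currents, $\partial S=\partial D$, and $D$ lies in an $m$ plane and has constant orientation.

A current $T$ is *$F$ minimizing* if $F(T\llcorner K)\le F(T\llcorner K+S)$ for all compact $K\subseteq U$ and all integer rectifiable cycles $S$ supported in $K$.

*First variation.* For $L\in\operatorname{Hom}(\mathbf R^n,\mathbf R^n)$ and a vector field $X$ define
$$B_F(z,\xi)\bullet L=\tfrac{d}{dt}\big|_{t=0}F\big(z,{\textstyle\bigwedge_m}(1+tL)\xi\big),$$
$$\delta F(X)(z,\xi)=F_z(z,\xi)\bullet X(z)+B_F(z,\xi)\bullet DX(z).$$
A surface $T$ is *$F$ stationary* if $\int\delta F(X)\,d\|T\|=0$ for all smooth $X$ with compact support in $U$. Minimizers are stationary. Both properties are preserved by diffeomorphisms when the integrand is transformed accordingly.

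*Quadratically exposed integrands.* An even integrand $F_0$ independent of $z$ is *quadratically exposed* if there is $c>0$ with the following property. For every unit simple $m$ vector $\eta$ there is $N\in\operatorname{Hom}(\mathbf R^n,\mathbf R^n)$ with $|N|=1$ which vanishes on the plane of $\eta$ and satisfies
$$B_{F_0}(\xi)\bullet N\ge c\,|\xi-\eta|^2\quad\text{for all unit simple }\xi\text{ with }\xi\bullet\eta\ge0.\tag{1}$$
This condition is due to Jakimiuk, Kolasiński and Leśniak and weakens one of De Rosa and Tione [DT22]; see [DFT26, §§1–2]. For a uniformly convex norm $\phi$ in codimension one and a plane with unit normal $v$, one takes $N$ proportional to $z\mapsto(v\bullet z)\nabla\phi(v)$.

**Organization of the paper.** Section 2 collects the measure theoretic tools. Section 3 proves a Caccioppoli inequality relative to a graph that solves the Euler–Lagrange system approximately. Section 4 identifies the blow ups. Section 5 proves approximate differentiability of every order and deduces 1.2 and 1.3.

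## 2 Higher order rectifiability and compactness

The following is the case $\alpha=0$ of [San19, 5.4].

**2.1 Theorem (Santilli).** *Suppose $k\ge1$ is an integer, $A\subseteq\mathbf R^n$, and $\mathscr H^m\llcorner A$ is $\sigma$ finite. Suppose every $a\in A$ belongs to an $m$ dimensional submanifold $M$ of class $k$ such that*
$$\lim_{r\to0}r^{-m}\mathscr H^m\big(A\cap\mathbf B(a,r)\cap\{z:\operatorname{dist}(z,M)>\epsilon r^k\}\big)=0\quad\text{for every }\epsilon>0.$$

*Then $A$ is countably $(\mathscr H^m,m)$ rectifiable of class $k$.*

**2.2 Lemma.** *Suppose a Borel set $A$ is countably $(\mathscr H^m,m)$ rectifiable of class $k$ for every positive integer $k$.*

*Then $A$ is countably $(\mathscr H^m,m)$ rectifiable of class $\infty$.*

*Proof.* We may assume that $A$ is the graph of $f|E$, where $E\subseteq\mathbf R^m$ is compact and $f$ is of class $1$. Two submanifolds of class $1$ have the same tangent plane at $\mathscr H^m$ almost all common points. Hence, for each $k$, almost all of $E$ is covered by countably many sets $\{f=g\}$ with $g:\mathbf R^m\to\mathbf R^{n-m}$ of class $k$.

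Let $\epsilon>0$. Selecting finitely many disjoint compact subsets of these sets and using cut-off functions, we find $g_k$ of class $k$ with
$$\mathscr L^m(E\sim\{f=g_k\})<2^{-k}\epsilon.$$
Let $K$ be the support of $\mathscr L^m\llcorner\big(E\cap\bigcap_k\{f=g_k\}\big)$. Then $\mathscr L^m(E\sim K)<\epsilon$.

If $l\le k\le k'$, then $D^lg_k=D^lg_{k'}$ almost everywhere on $K$, hence everywhere on $K$. These common derivatives satisfy Whitney's compatibility conditions of every order. By [Whi34] there is a function of class $\infty$ equal to $f$ on $K$. Since $\epsilon$ is arbitrary, the conclusion follows. ∎

We quote the following lower mass bound.

**2.3 Theorem.** *Suppose $T$ is as in 1.2 or 1.3.*

*Then for every compact $K\subseteq U$ there is $c>0$ such that*
$$\|T\|\,\mathbf B(z,r)\ge c\,r^m\quad\text{for }z\in K\cap\operatorname{spt}T,\ 0<r\le c.$$
*In particular $\mathscr H^m\llcorner\operatorname{spt}T$ is absolutely continuous with respect to $\|T\|$.*

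For minimizers, see [Fed69, 5.1.6]. For the area, the bound follows from the monotonicity formula [All72]. For the other integrands in 1.3, it follows from the anisotropic Michael–Simon inequality
$$\|V\|(\mathbf R^n)^{(m-1)/m}\le C\,\|\delta_FV\|(\mathbf R^n),$$
valid for compactly supported rectifiable varifolds $V$ of density at least one. This inequality is due to Firester and Tsiamis [FT26] for a large class of integrands. De Philippis, Gennaioli, Pigati and Rindler proved it for a class containing all quadratically exposed integrands; see [DFT26, §2.2]. The deduction of the mass bound is [DP26, Corollary 1.12(i)]. The last assertion of 2.3 follows from [Fed69, 2.10.19(3)].

**2.4 Lemma.** *Suppose $\Omega\subseteq\mathbf R^m$ is open, $\mu_i$ are nonnegative Radon measures on $\Omega$, and $Y_i$ and $Y_i'$ are matrix and vector valued measures such that*
$$D\mu_i=\operatorname{div}Y_i+Y_i',\qquad\sup_i\big(\mu_i(\Omega)+|Y_i'|(\Omega)\big)<\infty,\qquad|Y_i|(\Omega)\to0.$$

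*Then a subsequence of $\mu_i$ converges, in total variation on compact sets, to an absolutely continuous measure.*

*Proof.* Multiplying $\mu_i$ by a nonnegative cut-off function preserves the form of the hypotheses. By a diagonal argument we may therefore assume that $\Omega=\mathbf R^m$ and that all supports lie in one compact set.

Let $K$ be the gradient of the fundamental solution of the Laplacian. Then
$$\mu_i=K*\operatorname{div}Y_i+h_i,\qquad h_i=K*Y_i',$$
where the components are contracted. Since $K$ is locally summable, a subsequence of $h_i$ converges in $L^1_{\rm loc}$ to some $h$. The first summand tends to zero as a distribution. So $h$ is nonnegative, has compact support, and $\mu_i(\mathbf R^m)\to\int h$.

Let $\eta_s$ be a standard mollifier. By lower semicontinuity choose $0<s_i<1/i$ with
$$|\mu_i-h\mathscr L^m|(\mathbf R^m)\le\|\mu_i*\eta_{s_i}-h\|_{L^1}+1/i.$$
The weak $(1,1)$ estimate of Calderón and Zygmund shows that $K*\operatorname{div}(Y_i*\eta_{s_i})\to0$ in measure. Thus the nonnegative functions $\mu_i*\eta_{s_i}$ converge to $h$ in measure, and their integrals converge to $\int h$. By Scheffé's lemma they converge in $L^1$. ∎

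**2.5 Remark.** This is a form of Allard's strong constancy lemma [All86]. The proof follows [DDG18].

## 3 A Caccioppoli inequality

In sections 3 and 4 we fix $Q>0$ and an integrand $G_0$ independent of $z$. In *case I*, $G_0$ is elliptic and $Q$ is an integer. In *case II*, $G_0$ is even and quadratically exposed. The constants $c$ and $C$ depend only on $m,n,Q,G_0$. Let $Z=\{z:|x|<1,\ |y|<1\}$.

**3.1 Definition.** Suppose $G$ is an integrand on a neighbourhood of the closure of $Z$. Let $\kappa(G)$ be the $C^3$ norm of $G-G_0$ on the product of $Z$ with the manifold of unit simple $m$ vectors. Put
$$g(x,y,p)=G((x,y),\gamma(p)),\qquad\mathcal M_G(u)=g_y(x,u,Du)-\operatorname{div}\big[g_p(x,u,Du)\big],$$
$$\lambda(x)=g(x,0,0),\qquad b(x)=g_p(x,0,0),\qquad\sigma=\mathcal M_G(0)=g_y(\cdot,0,0)-\operatorname{div}b,$$
$$\nu(x)v=\big(-\lambda(x)^{-1}b(x)^*v,\ v\big)\quad\text{for }v\in\mathbf R^{n-m}.$$
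The objects associated with $G_0$ are written $g_0,\lambda_0,b_0,\nu_0$. Finally let $\mathcal A=D^2g_0(0)$ and $\mathcal Lu=-\operatorname{div}(\mathcal A\,Du)$.

We record two identities. Given $L$ and $p$, write $L(v+pv)=(L'v,L''v)$ for $v\in\mathbf R^m$. Then
$${\textstyle\bigwedge_m}(1+tL)\gamma(p)=\det(1+tL')\,\gamma\big((p+tL'')(1+tL')^{-1}\big),$$
and therefore
$$B_G(z,\gamma(p))\bullet L=g\operatorname{trace}L'+g_p\bullet(L''-pL').\tag{2}$$
If $X=(X',X'')$ depends only on $x$, this gives
$$\delta G(X)((x,0),e)=\operatorname{div}(\lambda X'+b^*X'')+\sigma\bullet X''.$$
In particular, for every smooth function $\varphi$ of $x$ with values in $\mathbf R^{n-m}$,
$$\delta G(\nu\varphi)((x,0),e)=\sigma(x)\bullet\varphi(x).\tag{3}$$

**3.2 Definition.** A pair $(G,S)$ is *admissible* if $G$ is as in 3.1, $S$ is a surface in $Z$ with
$$\operatorname{spt}S\subseteq\{|y|\le1/2\},\qquad\|S\|(Z)\le2Q\boldsymbol\alpha(m),$$
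and the following holds.

- In case I, $S$ is a $G$ minimizing integer rectifiable current without boundary in $Z$, and $\pi_\#S=Q[\![\mathbf U(0,1)]\!]$.
- In case II, $S$ is $G$ stationary and $\xi^0\ge0$ almost everywhere.

In both cases stationarity may be tested with fields that are compactly supported in $x$ only.

**3.3 Lemma.** *The symbol of $\mathcal L$ is invertible at every nonzero frequency. In case II, the map $N$ of (1) for $\eta=e$ has the form $N(x,y)=\nu_0N''y$ for an endomorphism $N''$ of $\mathbf R^{n-m}$.*

*Proof.* In case I, apply ellipticity to the graphs of $t\varphi$, with $\varphi$ smooth and compactly supported, and let $t\to0$. This yields $\int\mathcal A(D\varphi,D\varphi)\ge c\int|D\varphi|^2$, so the symbol is positive definite.

In case II write $N(x,y)=(N'y,N''y)$. By (2),
$$B_{G_0}(\gamma(p))\bullet N=g_0(p)\operatorname{trace}(N'p)+Dg_0(p)\bullet(N''p-pN'p).$$
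By (1) this function has a minimum at $p=0$. Its linear part is $\operatorname{trace}\big((\lambda_0N'+b_0^*N'')p\big)$, which must vanish. This gives the form of $N$.

If $p$ has rank one, then $pN'p=\operatorname{trace}(N'p)\,p$, and the quadratic part reduces to $\mathcal A(p,N''p)$. By (1) this is positive. Hence the symbol is injective. ∎

**3.4 Theorem.** *There is $\kappa_0>0$ such that every admissible pair $(G,S)$ with $\kappa(G)\le\kappa_0$ satisfies*
$$\int_{\mathbf C(1/2)}\tau^2\,d\|S\|\le CH,\qquad\text{where }H=\int|y|^2\,d\|S\|+\sup_{|x|<1}|\sigma(x)|^2.$$

*Proof.* Write $\kappa=\kappa(G)$. The mass bound gives $\int|\sigma||y|\,d\|S\|\le CH$.

*Case I.* Put $\mathbf e(\xi)=|\xi|-\xi^0$, which equals $\tau^2/2$ for unit $\xi$, and let
$$E(t)=\int_{\mathbf C(t)}\mathbf e(\xi)\,d\|S\|.$$
Define an $m$ form by
$$\omega(z,\xi)=\big(\lambda(x)+\operatorname{div}b(x)\bullet y\big)\xi^0+b(x)\bullet\xi^1.$$
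It is exact on $Z$, because
$$\omega=\lambda\,dx_1\wedge\dots\wedge dx_m+d\sum_{j=1}^m(-1)^{j-1}(be_j\bullet y)\,dx_1\wedge\dots\wedge\widehat{dx_j}\wedge\dots\wedge dx_m.$$
We have $G-\omega=R_G+(\sigma\bullet y)\xi^0$, where
$$R_G(z,\xi)=G(z,\xi)-\big(\lambda(x)+g_y(x,0,0)\bullet y\big)\xi^0-b(x)\bullet\xi^1.$$
The remainder $R_G$ depends linearly on $G$. For $z\in Z$ and simple $\xi$ it satisfies
$$|R_G|\le C\big(|y|^2|\xi|+\mathbf e(\xi)\big),\qquad|R_G-R_{G_0}|\le C\kappa\big(|y|^2|\xi|+\mathbf e(\xi)\big).\tag{4}$$
If $\xi^0\ge|\xi|/2$, this is Taylor's formula for $g$ and $g-g_0$ in the variables $(y,p)$. Otherwise $\mathbf e(\xi)\ge|\xi|/2$ and (4) is immediate.

Fix $1/2\le s<t\le3/4$ and put
$$\Delta=E(t)-E(s)+(t-s)^{-2}H,\qquad S''=S\llcorner(\mathbf C(t)\sim\mathbf C(s)).$$
Choose a smooth $\chi:\mathbf R^m\to[0,1]$ with compact support in $\mathbf U(0,t)$, equal to $1$ on $\mathbf U(0,s)$, with $|D\chi|\le2/(t-s)$. Define
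$$f_1(x,y)=(x,\chi(x)y),\qquad f_2(x,y)=(x,(1-\chi(x))y).$$

Let $f$ be either map, let $\xi$ be unit and simple, and let $\eta=\bigwedge_mDf(z)\xi$. Then $\eta^0=\xi^0$. The part of $Df$ containing $D\chi$ has rank one, so it enters $\bigwedge_mDf$ linearly. Hence
$$|\eta-\xi^0e|\le C\big(\tau+|y|/(t-s)\big).$$
If $\xi^0\ge1/2$, then $\mathbf e(\eta)\le|\eta-\xi^0e|^2$. If $\xi^0<1/2$, then $\tau>1$ and $\mathbf e(\eta)\le2|\eta|$. In either case
$$\mathbf e(\eta)\le C\big(\tau^2+|y|^2/(t-s)^2\big),\qquad|\eta|\le1+\mathbf e(\eta).$$

The integral of a form over $f_\#S''$ equals that of its pull-back over $S''$. For a positive integrand the former is at most the latter, since cancellation can only decrease it. So (4) gives, for $j=1,2$,
$$\int(G-\omega)\,d\|f_{j\#}S''\|\le C\Delta,\qquad\int R_{G_0}\,d\|f_{j\#}S''\|\le C\Delta.\tag{5}$$

We first use minimality. The map $f_2$ is the identity near $\{|x|=t\}$. Thus
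$$f_{2\#}(S\llcorner\mathbf C(t))=Q[\![\mathbf U(0,s)\times\{0\}]\!]+f_{2\#}S''$$
has the same boundary as $S\llcorner\mathbf C(t)$. Moreover $G-\omega$ vanishes at $((x,0),e)$. Minimality, the exactness of $\omega$ and (5) yield $\int_{\mathbf C(t)}(G-\omega)\,d\|S\|\le C\Delta$. Using (4) on $\mathbf C(t)\sim\mathbf C(s)$, we obtain
$$\int_{\mathbf C(s)}R_G\,d\|S\|\le C\Delta.\tag{6}$$

We next use ellipticity. Since $f_1(x,y)=(x,0)$ near $\{|x|=t\}$, the current
$$S'=f_{1\#}(S\llcorner\mathbf C(t))=S\llcorner\mathbf C(s)+f_{1\#}S''$$
has the same boundary as $D=Q[\![\mathbf U(0,t)\times\{0\}]\!]$. Constant forms have equal integrals over $S'$ and $D$. Therefore
$$\mathbf M(S')-\mathbf M(D)=\int\mathbf e(\xi)\,d\|S'\|\ge E(s),\qquad G_0(S')-G_0(D)=\int R_{G_0}\,d\|S'\|.$$
Ellipticity, followed by (5), (4) and (6), gives
$$cE(s)\le\int_{\mathbf C(s)}R_{G_0}\,d\|S\|+C\Delta\le C\kappa E(s)+C\Delta.$$

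For small $\kappa_0$ we conclude that $E(s)\le C\Delta$, and hence
$$E(s)\le\frac{C}{C+1}E(t)+\frac{H}{(t-s)^2}\quad\text{for }\tfrac12\le s<t\le\tfrac34.$$
The iteration lemma [Giu03, Lemma 6.1] implies $E(1/2)\le CH$.

*Case II.* Take $N$ and $N''$ from 3.3. For $|x|<1$ let $N_x$ be the linear map $(x',y')\mapsto\nu(x)N''y'$.

By (2), the function $\xi\mapsto B_G((x,0),\xi)\bullet N_x$ vanishes at $e$ together with its differential. The same is true of $\xi\mapsto B_{G_0}(\xi)\bullet N$. Their difference has $C^2$ norm at most $C\kappa$ on the unit simple vectors, so it is bounded by $C\kappa\tau^2$.

Also $B_G(z,e)\bullet N_x=0$ for every $z$. Replacing $(x,0)$ by $z=(x,y)$ therefore changes the first function by at most $C|y|\tau$. For small $\kappa_0$ we obtain from (1) that
$$B_G(z,\xi)\bullet N_x\ge c\tau^2-C|y|\tau\quad\text{whenever }\xi^0\ge0.\tag{7}$$

Fix a smooth $\chi:\mathbf R^m\to[0,1]$ with compact support in $\mathbf U(0,1)$, equal to $1$ on $\mathbf U(0,1/2)$. Let
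$$X(x,y)=\chi(x)^2\nu(x)N''y.$$
Write $X^y$ for the field, depending on $x$ only, obtained by freezing $y$. At $z=(x,y)$ we have
$$\delta G(X)(z,\xi)=\chi^2B_G(z,\xi)\bullet N_x+\delta G(X^y)(z,\xi).$$
By (3), $\delta G(X^y)((x,0),e)=\chi^2\sigma\bullet N''y$. Since $|X^y|+|DX^y|\le C\chi|y|$, it follows that
$$|\delta G(X^y)(z,\xi)|\le C|\sigma||y|+C\chi|y|(|y|+\tau).$$
Stationarity and (7) now give
$$\int\chi^2\tau^2\,d\|S\|\le C\int\big(\chi\tau|y|+|y|^2+|\sigma||y|\big)\,d\|S\|.$$
Young's inequality completes the proof. ∎

**3.5 Remark.** The two complementary cut-off maps in case I are modelled on Evans's argument for quasiconvex integrals [Eva86]. For constant integrands and flat comparison planes, the inequality of case II goes back to [All86] and [DT22]; see also [DFT26, §2.1].

## 4 Single valued blow ups

**4.1 Theorem.** *Suppose $(G_i,S_i)$ are admissible, $S_i=(W_i,\theta_i,\xi_i)$, $0<\epsilon_i\to0$, and the following conditions hold.*

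1. *$\kappa(G_i)\to0$, $\sup\{|y|:z\in\operatorname{spt}S_i\}\to0$, and $\pi_\#\|S_i\|\to Q\mathscr L^m$ weakly in $\mathbf U(0,1)$.*
2. *There are Borel sets $D_i\subseteq\mathbf R^m$ with $\mathscr L^m(D_i)\to0$ such that $W_i\sim\pi^{-1}[D_i]$ lies in the graph of a continuous function $w_i$.*
3. *$\int|y|^2\,d\|S_i\|\le2\epsilon_i^2$, and $\epsilon_i^{-1}\mathcal M_{G_i}(0)$ converges uniformly on $\mathbf U(0,1)$ to a bounded function $s$.*

*Then there is $u\in L^2(\mathbf U(0,1/2),\mathbf R^{n-m})$ with $Q\int|u|^2\le2$ and $\mathcal Lu+s=0$ in the sense of distributions, such that along a subsequence*
$$\epsilon_i^{-2}\int_{\mathbf C(t)}|y-\epsilon_iR(x)|^2\,d\|S_i\|\to Q\int_{\mathbf U(0,t)}|u-R|^2\,d\mathscr L^m\tag{8}$$
*for every $0<t<1/2$ and every continuous $R:\mathbf R^m\to\mathbf R^{n-m}$.*

*Proof.* Write $\kappa_i=\kappa(G_i)$. All integrals with respect to $\|S_i\|$ are taken over $\mathbf C(1/2)$, and all test functions $\varphi$ have compact support in $\mathbf U(0,1/2)$. By 3.4,
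$$\int\tau^2\,d\|S_i\|=O(\epsilon_i^2).\tag{9}$$

*Step 1. Horizontal variations.* Let $X=\varphi(x)\psi(y)e_j$, where $1\le j\le m$ and $\varphi,\psi$ are smooth real functions. Then
$$\delta G_i(X)=\lambda_0\big[\psi\,D_j\varphi+\varphi\,D\psi(\xi^1e_j)\big]+Y\bullet D\varphi+Y'\varphi,\tag{10}$$
where $Y$ and $Y'$ do not depend on $\varphi$ and satisfy
$$|Y|\le C(\kappa_i+\tau)|\psi|,\qquad|Y'|\le C\kappa_i|\psi|+C(\kappa_i+\tau)\tau|D\psi|.$$
If $\xi^0\ge1/2$, this follows from (2) with $L''=0$ and $L'v=(\psi\,D\varphi(v)+\varphi\,D\psi(pv))e_j$, together with $|(G_i)_z|\le C\kappa_i$. If $\xi^0<1/2$, then $\tau>1$ and the bounds are immediate.

*Step 2. Convergence of moments.* Consider on $\mathbf U(0,1/2)$ the measures
$$\mu_i^0=\pi_\#\|S_i\|,\qquad\mu_i^1=\pi_\#\big(\epsilon_i^{-1}y\,\|S_i\|\big),\qquad\mu_i^2=\pi_\#\big(\epsilon_i^{-2}|y|^2\,\|S_i\|\big).$$
Take $\psi=1$ or $\psi(y)=|\epsilon_i^{-1}y-v|^2$, where $v$ is zero or a coordinate vector. By (9) and Hölder's inequality, the integrals of $\psi$ and $\tau|D\psi|$ are bounded independently of $i$. Moreover
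$$\int\tau\psi\,d\|S_i\|\le2\int\tau\,d\|S_i\|+2\Big(\sup_{\operatorname{spt}S_i}|y|\Big)\epsilon_i^{-2}\int\tau|y|\,d\|S_i\|\to0.$$

By stationarity and (10), the nonnegative measures $\pi_\#(\psi\|S_i\|)$ satisfy the hypotheses of 2.4. Passing to a subsequence and taking linear combinations, we find functions $u$ and $q$ such that
$$\mu_i^0\to Q\mathscr L^m,\qquad\mu_i^1\to Qu\,\mathscr L^m,\qquad\mu_i^2\to Qq\,\mathscr L^m$$
in total variation on compact sets. Clearly $Q\int q\le2$.

Outside $D_i$ we have
$$\mu_i^1=\epsilon_i^{-1}w_i\,\mu_i^0,\qquad\mu_i^2=\epsilon_i^{-2}|w_i|^2\mu_i^0.$$
So the densities $d_i^0,d_i^1,d_i^2$ of the absolutely continuous parts satisfy $|d_i^1|^2=d_i^0d_i^2$ almost everywhere outside $D_i$. These densities converge locally in measure, and $\mathscr L^m(D_i)\to0$. Hence $q=|u|^2$. Expanding the square now gives (8).

*Step 3. The gradient.* Use (10) with $\psi$ equal to a component of $y/\epsilon_i$. By (9), the integrals of $|Y|$ and $|Y'|$ tend to zero. Hence
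$$\pi_\#\big(\epsilon_i^{-1}\xi^1\,\|S_i\|\big)\to Q\,Du\quad\text{as distributions.}\tag{11}$$

*Step 4. The equation.* Now let $\varphi$ take values in $\mathbf R^{n-m}$, and write $\nu_0\varphi=(h,\varphi)$. By (2) and (3), the function $p\mapsto\delta G_0(\nu_0\varphi)(z,\gamma(p))$ is independent of $y$, vanishes at $p=0$, and has there the differential
$$\ell_x(p)=\mathcal A(p,D\varphi)+(b_0\bullet p)\operatorname{div}h-b_0\bullet(p\,Dh).$$

Let $\nu_i$ and $\sigma_i$ be associated with $G_i$. As functions of $(y,\xi)$, the quantities $\delta G_i(\nu_i\varphi)$ and $\delta G_0(\nu_0\varphi)$ differ by $O(\kappa_i)$ in $C^1$. Using (3) once more, we get
$$\delta G_i(\nu_i\varphi)(z,\xi)=\sigma_i\bullet\varphi+\ell_x(\xi^1)+O\big(\kappa_i(|y|+\tau)+\tau^2\big),$$
with constants depending on $\varphi$.

Integrate with respect to $\|S_i\|$ and divide by $\epsilon_i$. By stationarity, (9) and (11), the limit is
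$$\int s\bullet\varphi+\int\ell_x(Du)=0,$$
where the second integral is a distributional pairing. The last two terms of $\ell_x$ cancel after integration by parts, since
$$\int(b_0\bullet Du)\operatorname{div}h=-\int u\bullet b_0(\nabla\operatorname{div}h)=\int b_0\bullet(Du\,Dh).$$
What remains is $\mathcal Lu+s=0$. ∎

## 5 Approximate differentiability and rectifiability

In this section $F$ is an integrand on $U$, which may depend on the point, and $T=(W,\theta,\xi)$ is a surface in $U$.

- In *case I*, $F$ and $T$ are as in 1.2.
- In *case II*, $F$ is even, $F(a,\cdot)$ is quadratically exposed for every $a\in U$, and $T$ is $F$ stationary.

**5.1 Definition.** A point $a\in W$ is *good* if, after an isometry taking $a$ to $0$, the following three conditions hold.

1. There is $Q>0$ such that the weight measures of the dilations $(z\mapsto z/\rho)_\#T$ converge to $Q\,\mathscr H^m\llcorner(\mathbf R^m\times\{0\})$ as $\rho\to0$. In case I the dilated currents also converge to $Q[\![\mathbf R^m\times\{0\}]\!]$.
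2. There is a function $w$ of class $1$ with $\boldsymbol\Theta^m(\mathscr H^m\llcorner(W\sim\operatorname{gr}w),0)=0$.
3. $|y|=o(|z|)$ as $z=(x,y)\to0$ in $\operatorname{spt}T$.

By rectifiability and [Fed69, 2.10.19(4)], conditions 1 and 2 hold at $\|T\|$ almost every point. Under the lower bound of 2.3, condition 1 implies condition 3. So in 1.2 and 1.3 almost every point is good.

For 5.2 and 5.3 we fix a good point $0$, an integer $k\ge2$, and
$$\beta=k-\tfrac12,\qquad G_0=F(0,\cdot).$$
In case II we reorient $T$ so that $\xi^0\ge0$, which is allowed because $F$ is even.

After a dilation, the set $\{|x|\le1,\ |y|\le2\}$ lies in $U$, and $|y|\le|x|/2$ on its intersection with $\operatorname{spt}T$. For $0<\rho\le1$ put
$$T_\rho=\big((z\mapsto z/\rho)_\#T\big)\llcorner\{|x|<1,\ |y|<2\},\qquad F_\rho(z,\xi)=F(\rho z,\xi).$$
In case I, the constancy theorem shows that $\pi_\#T_\rho$ is an integer multiple of $[\![\mathbf U(0,1)]\!]$. By 5.1(1) this integer equals $Q$ for small $\rho$.

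Let $\mathcal P$ be the space of polynomial functions $\mathbf R^m\to\mathbf R^{n-m}$ of degree at most $k$, with the norm $\|P\|=\sum_j\|D^jP(0)\|/j!$. For $\|P\|\le2$ and $0<r\le1$ define
$$\mathcal E(\rho,r,P)=\Big(r^{-m-2}\int_{\mathbf C(r)}|y-P(x)|^2\,d\|T_\rho\|\Big)^{1/2}+r\sup_{|x|<r}|\mathcal M_{F_\rho}(P)(x)|.$$

**5.2 Lemma.** *There exist $0<\vartheta<1/4$, $1\le\Gamma<\infty$ and $0<r_0\le\Gamma^{-2}$ with the following property.*

*If $0<\rho\le1$, $0<r\le r_0$, $P\in\mathcal P$, $\|P\|\le1$ and $\mathcal E(\rho,r,P)\le r^\beta$, then there is $R\in\mathcal P$ with $\|R\|\le\Gamma$ and*
$$\mathcal E\big(\rho,\vartheta r,P+r^{1+\beta}R(\cdot/r)\big)\le(\vartheta r)^\beta.$$

*Proof.* We first choose the constants. Suppose $u\in L^2(\mathbf U(0,1/2))$ satisfies $Q\int|u|^2\le2$ and $\mathcal Lu+s=0$, where $s$ is a polynomial of degree at most $k-2$ with $|s|\le1$ on $\mathbf U(0,1)$. By 3.3 and the interior estimates for elliptic systems with constant coefficients, $u$ is smooth. Its Taylor polynomial $R$ of degree $k$ at $0$ satisfies
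$$\|R\|\le\Gamma,\qquad|u(x)-R(x)|\le\Gamma|x|^{k+1}\quad\text{for }|x|\le1/4,\tag{12}$$
with $\Gamma\ge1$ independent of $u$ and $s$. Comparing Taylor polynomials of degree $k-2$ shows that $\mathcal LR+s=0$. Choose $0<\vartheta<1/4$ with
$$\Gamma\,(Q\boldsymbol\alpha(m))^{1/2}\vartheta^{k}<\vartheta^\beta.$$

Suppose no $r_0$ works. Take counterexamples $\rho_i,r_i,P_i$ with $r_i\to0$, and put
$$\epsilon_i=r_i^\beta,\qquad\widehat P_i(x)=r_i^{-1}P_i(r_ix).$$
Then
$$\int|y-\widehat P_i(x)|^2\,d\|T_{\rho_ir_i}\|\le\epsilon_i^2.\tag{13}$$

The coefficients of $\widehat P_i$ of degree at least two tend to zero. By (13) and 5.1(3), its affine part tends to zero in $L^2(\|T_{\rho_ir_i}\|)$. By 5.1(1), these norms are uniformly equivalent, for large $i$, on the finite dimensional space of affine functions of $x$. Hence $\|\widehat P_i\|\to0$.

Define $\Phi_i(x,y)=(x,y+\widehat P_i(x))$ and
$$S_i=(\Phi_i^{-1})_\#T_{\rho_ir_i},\qquad G_i(z,\xi)=F_{\rho_ir_i}\big(\Phi_i(z),{\textstyle\bigwedge_m}D\Phi_i(z)\xi\big).$$
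The maps $\Phi_i$ converge smoothly to the identity on compact sets, and they preserve $\pi$ and the sign of $\xi^0$. Thus $(G_i,S_i)$ is admissible for large $i$, and 4.1(1) holds.

Condition 4.1(2) follows from 5.1(2). Indeed, the part of the dilated set $W$ lying off the dilated graph of $w$ has $\mathscr H^m$ measure tending to zero in $\{|x|<1,\ |y|<2\}$. We take for $D_i$ a Borel hull of its projection. The height bound in 4.1(3) follows from (13).

It remains to consider $\sigma_i=\mathcal M_{G_i}(0)$. By scaling,
$$\sigma_i(x)=r_i\,\mathcal M_{F_{\rho_i}}(P_i)(r_ix).$$
Since $\rho_i\le1$ and $\|P_i\|\le1$, each derivative of $\mathcal M_{F_{\rho_i}}(P_i)$ is bounded on the unit ball independently of $i$. Therefore, on $\mathbf U(0,1)$,
$$|\sigma_i/\epsilon_i|\le1,\qquad|D^{k-1}(\sigma_i/\epsilon_i)|=O(r_i^{k-\beta})=O(r_i^{1/2}).$$
By Taylor's formula, a subsequence of $\sigma_i/\epsilon_i$ converges uniformly to a polynomial $s$ of degree at most $k-2$ with $|s|\le1$.

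Apply 4.1 to obtain $u$, let $R$ be its Taylor polynomial of degree $k$, and put
$$\widetilde P_i=P_i+r_i^{1+\beta}R(\cdot/r_i).$$
The tangential Jacobians of $\Phi_i$ tend uniformly to $1$. By (8) and (12), the first summand of $\epsilon_i^{-1}\mathcal E(\rho_i,\vartheta r_i,\widetilde P_i)$ therefore converges to
$$\Big(\vartheta^{-m-2}Q\int_{\mathbf U(0,\vartheta)}|u-R|^2\Big)^{1/2}\le\Gamma\,(Q\boldsymbol\alpha(m))^{1/2}\vartheta^k<\vartheta^\beta.$$
The second summand equals $\vartheta\epsilon_i^{-1}\sup_{|x|<\vartheta}|\mathcal M_{G_i}(\epsilon_iR)|$. It tends to zero, because
$$\epsilon_i^{-1}\mathcal M_{G_i}(\epsilon_iR)=\epsilon_i^{-1}\sigma_i+\mathcal LR+O(\kappa(G_i)+\epsilon_i)\to s+\mathcal LR=0$$
uniformly. Thus $R$ satisfies the conclusion for large $i$, a contradiction. ∎

**5.3 Theorem.** *There is $P\in\mathcal P$ with $P(0)=0$, $DP(0)=0$ and*
$$\int_{\mathbf B(0,r)}|y-P(x)|^2\,d\|T\|=O(r^{m+2k+1})\quad\text{as }r\to0.\tag{14}$$

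*Proof.* Decrease $r_0$ so that $\Gamma r_0^{1/2}\le1-\vartheta^{1/2}$, and put $r_j=\vartheta^jr_0$. By 5.1 and the bound $\mathcal M_{F_\rho}(0)=O(\rho)$, we can fix $\rho$ with $\mathcal E(\rho,r_0,0)\le r_0^\beta$.

Starting from $P_0=0$, we use 5.2 to construct
$$P_{j+1}=P_j+r_j^{k+1/2}R_j(\cdot/r_j),\qquad\|R_j\|\le\Gamma,\qquad\mathcal E(\rho,r_j,P_j)\le r_j^\beta.$$
The construction never stops, because $\|P_{j+1}-P_j\|\le\Gamma r_j^{1/2}$ and hence $\|P_j\|\le1$ for all $j$.

The polynomials $P_j$ converge to some $P_\infty\in\mathcal P$. For $|x|\le r_j$,
$$|P_\infty(x)-P_j(x)|\le\sum_{l\ge j}\Gamma r_l^{k+1/2}(r_j/r_l)^k=\frac{\Gamma}{1-\vartheta^{1/2}}\,r_j^{k+1/2}.$$
Since $\|T_\rho\|\,\mathbf C(r)=O(r^m)$, we obtain
$$\int_{\mathbf C(r)}|y-P_\infty(x)|^2\,d\|T_\rho\|=O(r^{m+2k+1}),$$
first for $r=r_j$ and then for all small $r$. This is (14) with $P=\rho P_\infty(\cdot/\rho)$.

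The argument following (13) shows that $r^{-1}P(r\,\cdot)\to0$ as $r\to0$. Hence $P(0)=0$ and $DP(0)=0$. ∎

**5.4 Theorem.** *Suppose case I or case II holds and $\|T\|$ almost every point is good.*

*Then $W$ is countably $(\mathscr H^m,m)$ rectifiable of class $\infty$.*

*Proof.* Let $W'\subseteq W$ be a Borel set of good points with $\mathscr H^m(W\sim W')=0$. For a positive integer $j$ let $A=W'\cap\{\theta\ge1/j\}$.

Fix $k\ge2$ and $a\in A$, and let $M$ be the graph of the polynomial given by 5.3 at $a$. Then $a\in M$. By (14) and Chebyshev's inequality, for every $\epsilon>0$,
$$\mathscr H^m\big(A\cap\mathbf B(a,r)\cap\{z:\operatorname{dist}(z,M)>\epsilon r^k\}\big)\le j\epsilon^{-2}r^{-2k}\,O(r^{m+2k+1})=o(r^m).$$
Apply 2.1 for every $k$, then 2.2, and take the union over $j$. ∎

**5.5 Proof of 1.2 and 1.3.** As noted after 5.1, $\|T\|$ almost every point is good. By 2.3, $\mathscr H^m$ almost every point of $\operatorname{spt}T$ is a good point of $W$. So conclusion 1 follows from 5.4.

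For conclusion 2, let $a$ be good and let $M$ be the graph given by 5.3 for an integer $k$ with $m+2k+1>l(m+2)$. Suppose $r$ is small, $z\in\mathbf B(a,r)\cap\operatorname{spt}T$, and $d=\operatorname{dist}(z,M)>0$. Then $d\le r$. The ball $\mathbf B(z,d/2)$ lies in $\mathbf B(a,2r)$ and has distance at least $d/2$ from $M$. By 2.3 and (14),
$$c\,(d/2)^{m+2}\le\int_{\mathbf B(a,2r)}\operatorname{dist}(\cdot,M)^2\,d\|T\|=O(r^{m+2k+1}).$$
Hence $d=o(r^l)$ uniformly in $z$. ∎

**5.6 Remark.** Theorem 5.4 also applies, in local coordinates, to stationary rectifiable varifolds in a smooth Riemannian manifold whose density is bounded away from zero. Each frozen integrand is a linear image of the area, so it is quadratically exposed. The monotonicity formula provides the lower mass bound that makes almost every point good.

**5.7 Remark.** The density hypothesis in 1.3 cannot be omitted.

For each odd multiple $d$ of $2^{-j}$ in $(0,1)$, where $j\ge1$, put $c_d=2^{-j}j^{-2}$. Then $\sum_dc_d<\infty$. Define the convex function
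$$f(x)=\sum_dc_d\max\{x-d,0\}.$$
Let $V$ be the varifold in $(0,1)\times\mathbf R$ consisting of the graph of $f$ with density $(1+f'^2)^{1/2}$ and the half-lines $\{d\}\times(-\infty,f(d)]$ with densities $c_d$.

For a test field $X=(X_1,X_2)$, the first variation of area of the graph is
$$\int_0^1(1,f'(x))\bullet\tfrac{d}{dx}X(x,f(x))\,dx=-\sum_dc_dX_2(d,f(d)).$$
The half-lines contribute the opposite amount. So $V$ is rectifiable and stationary.

The measure $f''$ is purely atomic. Hence, for almost every $x$,
$$f(x+r)-f(x)-rf'(x)=o(r^2)\quad\text{as }r\to0+.$$
For small $r$ the interval $(x,x+r/2)$ contains an odd multiple of some $2^{-j}\ge r/16$. The same expression is therefore at least $c\,r^2/(\log r)^2$.

Suppose $f$ agreed with a function $g$ of class $3$ on a set of positive measure. At almost every density point $x$ of that set we would have $g'(x)=f'(x)$ and $g''(x)=0$. The expression would then be $O(r^3)$ along a sequence $r\to0+$, a contradiction. Thus $\|V\|$ is not carried by countably many curves of class $3$. By Fubini's theorem, products with $\mathbf R^{m-1}$ give examples in every dimension.
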